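# Exact designs by complete intersections on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a positive line bundle over a compact Kähler manifold $(M,\omega)$. In every codimension $k$ we construct smooth complete intersections of sections of $L^N$ whose currents of integration agree exactly with $N^k\omega^k$ on all forms of frequency at most $c\sqrt N$. No algebraic cycle of the same degree can improve on the order $\sqrt N$. Consequently, the best possible rate of equidistribution against $C^a$ forms is $N^{-a/2}$, for every $a>0$. In the point case we obtain well-separated designs of optimal order that are zero sets of polynomial systems, and we estimate their Riesz energies for all $s<2\dim_{\mathbb C} M$.

## 1. Introduction

There are two standard ways to measure how evenly $n$ points are spread over a compact manifold. One is the Riesz energy
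$$\mathcal E_s(z^1,\dots,z^n)=\sum_{i\ne j}G_s(z^i,z^j),\qquad G_s=\rho^{-s}\ \ (s\neq0),\qquad G_0=-\log\rho .$$
Here $\rho$ is the chordal distance of a fixed smooth embedding in Euclidean space. The other is the number of Laplace eigenfunctions that the points integrate exactly with equal weights.

On $S^2$, the zeros of a random polynomial have nearly minimal logarithmic energy [ABS]. Feng and Zelditch [FZ] studied the same question for systems of $m$ equations on an $m$-dimensional Kähler manifold. They found that for $m\ge3$ the clustering of random zeros raises the energy.

This leaves open whether the defect comes from the randomness or from the equations. The equations are a severe constraint: zero sets of systems have asymptotically at most a fraction $1/m!$ of the parameters of a general configuration of the same size. We show that, as far as orders of magnitude are concerned, the constraint costs nothing.

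Throughout, $M$ is a compact connected complex manifold of dimension $m$, and $(L,h)$ is a Hermitian holomorphic line bundle whose Chern form $\omega=c_1(L,h)$ is Kähler. Let $\Pi_\lambda$ be the span of the eigenforms of the Hodge Laplacian $\Delta$ with eigenvalue at most $\lambda^2$. We call an effective cycle $Z$ of codimension $k$ and class $N^kc_1(L)^k$ a **$\lambda$-design** if
$$\int_Z\psi=N^k\int_M\omega^k\wedge\psi\qquad\text{for all }(2m-2k)\text{-forms }\psi\in\Pi_\lambda. \tag{1}$$
Taking $\psi=P\omega^{m-k}$ shows that every function $P\in\Pi_\lambda$ has the same average over $Z$ as over $M$. For $k=m$ this is the usual definition of a design.

### 1.1. Minimal energies and designs

On $\mathbb{CP}^m$ with its chordal distance and for $0<s<2m$, the minimal energy of $n$ points is smaller than $n^2$ times the mean of $G_s$ by an amount of order $n^{1+s/2m}$ [ADG]. On $S^2$, the coefficient of $n$ in the minimal logarithmic energy is now known, by [BS] and the optimality of the triangular lattice [O].

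Bondarenko, Radchenko and Viazovska proved that $S^d$ carries $t$-designs with $O(t^d)$ points [BRV1], and that these can be taken well separated [BRV2]. The existence theorem was extended to compact manifolds in [EMO, GG], and to curves by Ehler [E]. In these constructions the points or curves can be modified locally and independently. A complete intersection of dimension zero in a surface already lacks this freedom.

### 1.2. Zeros of random polynomial systems

Normalized random zero currents of codimension $k$ converge to $\omega^k$ [SZ1]. Against $C^2$ forms the error is almost surely $O(\log N/N)$ [DS, DMM]. More regularity helps only up to a point, since the standard deviation of a smooth statistic is generically of order $N^{-1-m/2}$ [SZ2]. Among deterministic constructions, Donaldson's hypersurfaces [Do] and Fekete points [LO] equidistribute at the rate $N^{-1/2}$ against $C^1$ tests.

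For $0<s<\min(4,2m)$, and with the geodesic distance, the expected energy in [FZ] has the form
$$a_1N^{2m}+a_2N^{2m-2}+\dots+c_m(s)N^{m+s/2}+\cdots .$$
The intermediate terms come from curvature. For $m\geq3$, the coefficient $c_m(s)$ tends to $+\infty$ as $s\to4$.

### 1.3. Main results in the discrete case

The constants $c,C,N_0$ in the statements are positive and independent of $N$.

**Theorem 1.** *For every $N\ge N_0$ there are $f_1,\dots,f_m\in H^0(M,L^N)$ whose common zero set $Z$ consists of $n=N^m\int_M\omega^m$ simple points and has the following properties.*

- *$Z$ is a $c\sqrt N$-design.*
- *Distinct points of $Z$ are at distance at least $c/\sqrt N$.*

Both orders are optimal among all sets of $n$ points. On $\mathbb{CP}^m$, the functions $P\bar Q/|z|^{2t}$, with $P,Q$ homogeneous of degree $t$, have frequency $O(t)$. This gives the following.

**Corollary 1.** *If $t\ge1$ and $N\ge C_mt^2$, there are $m$ homogeneous polynomials of degree $N$ whose $N^m$ common zeros form a well-separated $t$-design in $\mathbb{CP}^m$.*

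The case $m=1$ is the theorem of [BRV2] for $S^2$. For the energies, put $I_s=\iint G_s\,\omega^m\otimes\omega^m$.

**Proposition 1.** *The zero sets of Theorem 1 satisfy*
$$\mathcal E_s(Z)=I_sN^{2m}+O(N^{m+s/2})\qquad(-\infty<s<2m,\ s\ne0),$$
$$\mathcal E_0(Z)=I_0N^{2m}-n\log\sqrt N+O(N^m).$$

Thus the curvature terms and the divergence at $s=4$ both disappear. On $\mathbb{CP}^m$, for $0<s<2m$, the error has the order of the second term of the minimal energy. Our results concern orders only: we determine neither the best constant $c$ nor the sign of the term of order $N^{m+s/2}$.

### 1.4. The case of arbitrary codimension

Theorem 1 is the last step of a flag of designs.

**Theorem 2.** *The sections in Theorem 1 can be chosen so that, simultaneously for $k=1,\dots,m$, the complete intersection*
$$Z_k=\{f_1=\dots=f_k=0\}$$
*is smooth and is a $c\sqrt N$-design. Moreover,*
$$\operatorname{vol}(Z_k\cap B(x,r))\le Cr^{2m-2k}\qquad(x\in M,\ r\le N^{-1/2}). \tag{2}$$

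This determines how fast algebraic cycles can equidistribute. For $a>0$ set
$$D_a(Z)=\sup_{\|\psi\|_{C^a}\le1}\Big|N^{-k}\int_Z\psi-\int_M\omega^k\wedge\psi\Big|.$$

**Theorem 3.** *Let $1\le k\le m$ and $N\ge N_0$.*

- *The varieties of Theorem 2 satisfy $D_a(Z_k)\le C_aN^{-a/2}$ for every $a>0$.*
- *Every effective cycle $Z$ of class $N^kc_1(L)^k$ satisfies $D_a(Z)\ge c_aN^{-a/2}$. If $Z$ is a $\lambda$-design, then $\lambda\le C\sqrt N$.*

For the continuous energies of [FZ] we obtain the following.

**Proposition 2.** *If $k<m$ and $s<2(m-k)$, then*
$$\iint_{Z_k\times Z_k}G_s\,\omega^{m-k}\otimes\omega^{m-k}=I_sN^{2k}+O(N^{2k-m+s/2}).$$

The proof of Theorems 1 and 2 starts from a uniformly transverse system of Donaldson and Auroux [Do, A1], and ends with a Brouwer degree argument of the kind introduced for designs in [BRV1]. In between, we vary the Hermitian metric and let it carry the zero sets along, using Moser's isotopy. The discrepancy is then $dd^c$ of a sum of two terms. One comes from the zeros and stays bounded. The other comes from the metric, and can be made large in any prescribed direction. For $k>1$ this last step uses the nonlinearity of $(\omega+dd^c\varphi)^k$.

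### 1.5. Balanced metrics

A polarized Kähler manifold is *balanced at level $t$* if the Bergman kernel of the $t$-th power of the polarization is constant on the diagonal. Homogeneous manifolds are balanced at all levels. Theorem 2 gives complete intersections that are balanced at many levels at once.

**Corollary 2.** *For $1\le k<m$ and $N\geq N_0$, there is a smooth intersection $Z\subset\mathbb{CP}^m$ of $k$ hypersurfaces of degree $N$ on which the Fubini–Study metric is balanced at every level $t\le c\sqrt N$.*

Indeed, by (1) the restriction map $H^0(\mathbb{CP}^m,\mathcal O(t))\to H^0(Z,\mathcal O(t))$ is an isometry for the normalized volumes. It is onto, because $Z$ is a complete intersection of positive dimension. So the Bergman kernel of $Z$ is the restriction of that of $\mathbb{CP}^m$.

## 2. Background

### 2.1. Forms of bounded frequency

Let $r(z,w)$ be the geodesic distance. If $F\in C_c^\infty(\mathbb R)$ is even and $\lambda\ge1$, the kernel $K$ of $F(\sqrt\Delta/\lambda)$ on forms satisfies
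$$|K(z,w)|+\lambda^{-1}|\nabla_zK(z,w)|\le C_F\lambda^{2m}\big(1+\lambda r(z,w)\big)^{-2m-1}. \tag{3}$$
This is the standard consequence of finite propagation speed and of elliptic estimates on balls of radius $1/\lambda$ [CGT].

For a current $\nu$ of order zero, with mass measure $|\nu|$, put
$$\|\nu\|_\lambda=\lambda^{2m}\sup_x|\nu|(B(x,1/\lambda)).$$

**Lemma 1.** *Let $\lambda\ge1$.*

*(i) If $\beta\in\Pi_\lambda$, then*
$$\|\nabla\beta\|_{L^1}\le C\lambda\|\beta\|_{L^1},\qquad |\langle\nu,\beta\rangle|\le C\|\nu\|_\lambda\|\beta\|_{L^1}.$$

*(ii) If $\nu$ vanishes on $\Pi_\lambda$, then for every $a>0$ and every integer $j>m$,*
$$|\langle\nu,\psi\rangle|\le C_a\lambda^{-a}\,|\nu|(M)\,\|\psi\|_{C^a},\qquad |\langle\nu,\psi\rangle|\le C_j\lambda^{-2j}\|\nu\|_\lambda\|\Delta^j\psi\|_{L^1}.$$

*Proof.* By (3), the operators $F(\sqrt\Delta/\lambda)$ are uniformly bounded on $C^0$, and
$$\sup_w\int|K(z,w)|\,d|\nu|(z)\le C\|\nu\|_\lambda .$$
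Taking $F=1$ on $[-1,1]$ gives (i).

For (ii), choose an even $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Put $\theta_j(x)=x^{-2j}(\chi(x/2)-\chi(x))$. For smooth $\psi$,
$$\psi=\chi(\sqrt\Delta/\lambda)\psi+\sum_{i\ge0}(2^i\lambda)^{-2j}\,\theta_j\big(\sqrt\Delta/(2^i\lambda)\big)\Delta^j\psi,$$
and $\nu$ annihilates the first term. Since $\|\nu\|_{2^i\lambda}\le2^{2mi}\|\nu\|_\lambda$, the second estimate follows. So does the first when $a=2j$ for an integer $j\ge1$.

For general $a$, take $2j>a$. Mollification in charts gives $\psi=\psi'+\psi''$ with
$$\|\psi'\|_{C^0}+\lambda^{-2j}\|\psi''\|_{C^{2j}}\le C\lambda^{-a}\|\psi\|_{C^a},$$
and the first estimate follows. ∎

### 2.2. Kähler geometry at the scale $N^{-1/2}$

We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. **From here to the end of §3, all distances and norms refer to the rescaled metric $\Omega=N\omega$, and $N$ is large.** Every ball of fixed radius has holomorphic coordinates in which $\Omega$ tends in $C^\infty$ to the standard form $\Omega_0$ as $N\to\infty$, uniformly in the center.

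For a real function $\varphi$, the metric $h^Ne^{-\varphi}$ has Chern form
$$\Omega_\varphi=\Omega+dd^c\varphi.$$
Call $\varphi$ *admissible* if $\|dd^c\varphi\|_{C^2}\le\delta_0$, where $\delta_0=\delta_0(m)$ is small enough to force $\Omega_\varphi\ge\Omega/2$. No bound is imposed on $\varphi$ or $d\varphi$. By the local $dd^c$-lemma and Schauder estimates, on each unit ball $L^N$ has a holomorphic frame in which the weight of $h^Ne^{-\varphi}$ is bounded in $C^3$, uniformly in $N$ and in admissible $\varphi$.

Norms with a subscript $\varphi$ refer to $h^Ne^{-\varphi}$ and its Chern connection. Let $P_\varphi$ be the corresponding orthogonal projection onto $H^0(M,L^N)$, for the volume form of $\Omega$.

**Lemma 2.** *For admissible $\varphi$ and smooth sections $\sigma$,*
$$\|\sigma-P_\varphi\sigma\|_{C^1,\varphi}\le C\|\bar\partial\sigma\|_{C^1,\varphi},$$
*with $C$ independent of $N$ and $\varphi$.*

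*Proof.* We use a well-known weighted form of Hörmander's estimate; compare [De]. Put $v=\sigma-P_\varphi\sigma$ and fix $x\in M$. For a small constant $b>0$, let $q$ be a smoothing of $-b\,r(x,\cdot)$ at unit scale, so that $|\nabla q|+|\nabla^2q|\le Cb$.

The section $ve^q$ is orthogonal to $H^0(M,L^N)$ for the metric $h^Ne^{-\varphi-q}$. The Chern form of this metric plus that of $K_M^{-1}$ is at least $\Omega/4$. Hörmander's estimate for the minimal solution therefore gives
$$\int|v|_\varphi^2e^q\le C\int|\bar\partial\sigma+v\,\bar\partial q|_\varphi^2e^q.$$
For small $b$, the term containing $\bar\partial q$ is absorbed on the left.

Volumes of balls grow polynomially, uniformly in $N$, so $\int e^q\le C$. Hence $\|v\|_{L^2(B(x,1)),\varphi}\le C\sup|\bar\partial\sigma|_\varphi$. Interior estimates for $\bar\partial$ in the frame above finish the proof. ∎

### 2.3. Transverse systems and their zeros

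A system $f=(f_1,\dots,f_k)$ of smooth sections is *$\eta$-transverse* if, wherever $|f|<\eta$, the derivative $\nabla f$ has a right inverse of norm at most $\eta^{-1}$. A perturbation of $C^1$-size less than $\epsilon<\eta$ leaves it $(\eta-\epsilon)$-transverse. We call $(f_1,\dots,f_m)$ an *$\eta$-flag* if each initial segment $(f_1,\dots,f_k)$ is $\eta$-transverse.

A sequence of sections of $\mathbb C^k\otimes L^N$ is *asymptotically holomorphic* if it is bounded in every $C^j$ and its $\bar\partial$ is $O(N^{-1/2})$ in every $C^j$. We use the following theorem of Donaldson and Auroux ([Do], [A1]; see also [A2, Theorem 1.1] with $r=0$).

> Given an asymptotically holomorphic sequence and $\epsilon>0$, there are $\eta>0$ and another such sequence which, for large $N$, is $\eta$-transverse and lies within $\epsilon$ of the first in $C^1$.

Apply this for $k=1,\dots,m$ in turn, each time with $\epsilon$ small enough to retain the transversality already obtained. Then apply Lemma 2 with $\varphi=0$, and multiply by a constant. We obtain $\eta>0$ and, for all large $N$,
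$$\text{a holomorphic }\eta\text{-flag } f^0\text{ with }\|f^0\|_{C^2}\le1. \tag{4}$$
The $C^2$ bound follows from the $C^0$ bound by Cauchy's estimates.

**Lemma 3.** *Let $\varphi$ be admissible, and let $f$ be a holomorphic $\eta/2$-flag for $h^Ne^{-\varphi}$ with $|f|_\varphi\le2$. The following hold with constants independent of $N$, $\varphi$ and $f$.*

*(i) Each $Z_k$ is smooth, and $\operatorname{vol}(Z_k\cap B(x,r))\le Cr^{2m-2k}$ for $r\le1$. The points of $Z_m$ are $c$-separated.*

*(ii) We have $[Z_k]-\Omega_\varphi^k=dd^cU_k$, where $U_k$ has mass at most $C$ in every unit ball.*

*Proof.* In the frames of §2.2, the $f_j$ are bounded holomorphic functions. By the quantitative implicit function theorem, in a neighborhood of fixed size of each of its points, $Z_k$ is a holomorphic graph of bounded slope over its tangent space. This proves (i).

For (ii), put $Z_0=M$ and
$$U_k=\sum_{j=1}^k\log|f_j|_\varphi^2\,[Z_{j-1}]\wedge\Omega_\varphi^{k-j}.$$
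The Poincaré–Lelong formula on $Z_{j-1}$ reads
$$dd^c\big(\log|f_j|^2_\varphi\,[Z_{j-1}]\big)=[Z_j]-\Omega_\varphi\wedge[Z_{j-1}].$$
The sum therefore telescopes to the stated identity.

It remains to bound $\log|f_j|_\varphi$ locally in $L^1(Z_{j-1})$. In the graph coordinates at $x\in Z_{j-1}$, the section $f_j$ is a bounded holomorphic function $F$ on a ball of fixed radius. Either $|f_j(x)|_\varphi\ge\eta/2$, or transversality supplies a unit vector tangent to $Z_{j-1}$ on which $\nabla f_j$ has norm at least $\eta/2$. In both cases $|F(0)|+|dF(0)|\ge c$.

By Cauchy's estimate, $|F|\ge c'$ at some point near the center. Since $\log|F|$ is bounded above, the sub-mean value inequality at that point bounds its $L^1$ norm on a smaller ball of fixed radius. ∎

## 3. Proof of Theorems 1 and 2

The parameters are chosen in the following order: a small $\delta$, a large $\ell$, a small $\varepsilon$, and finally $N_0$.

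### 3.1. A family of local potentials

For a real $u\in C_c^\infty(\mathbb C^m)$ put
$$\tau_k(u)=\sum_{j=1}^k\binom kj\,u\,(dd^cu)^{j-1}\wedge\Omega_0^{k-j},$$
so that
$$dd^c\tau_k(u)=(\Omega_0+dd^cu)^k-\Omega_0^k .$$
Let $E=\bigoplus_{k=1}^m\Lambda_{\mathbb R}^{k-1,k-1}$ be the Euclidean space of tuples of constant real forms. Integrating coefficientwise, define
$$T(u)=\Big(\int_{\mathbb C^m}\tau_k(u)\,dV\Big)_{k=1}^m\in E .$$
The map $T$ is translation invariant, and it is additive on functions with disjoint supports. It also satisfies
$$T\big(t^2u(\cdot/t)\big)=t^{2m+2}\,T(u). \tag{5}$$

**Lemma 4.** *For every $\delta>0$ there are $R,\kappa>0$, an element $\gamma=(\gamma_k\Omega_0^{k-1})_k\in E$ with $\gamma_k\in\mathbb R$, and a continuous family $u_p\in C_c^\infty(B(0,R))$, indexed by $p\in E$ with $|p|\le1$, such that*
$$\|u_p\|_{C^4}\le\delta,\qquad T(u_p)=\gamma+\kappa p .$$

*Proof.* Let $\mathcal K\subset E$ be the convex cone generated by the vectors $T(u)$ with $\|u\|_{C^4}\le\delta/4$.

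We first show that $\mathcal K$ spans $E$. The vector $T(u)$ is obtained from the moments
$$m_j(u)=\int u\,(dd^cu)^{j-1}\,dV,\qquad 1\le j\le m,$$
by an invertible triangular linear map. Since $m_j$ is homogeneous of degree $j$ in $u$, it suffices to show that the values of each $m_j$ span $\Lambda_{\mathbb R}^{j-1,j-1}$.

Suppose that a constant real form $\beta$ of complementary bidegree annihilates these values. By Stokes' theorem, the multilinear form
$$\int u_1\,dd^cu_2\wedge\dots\wedge dd^cu_j\wedge\beta$$
is symmetric. It vanishes on the diagonal, hence identically. As $u_1$ is arbitrary, $dd^cu_2\wedge\dots\wedge dd^cu_j\wedge\beta=0$ at every point. Products of real $(1,1)$-forms span $\Lambda_{\mathbb R}^{j-1,j-1}$, so $\beta=0$.

Thus $\mathcal K$ has nonempty interior. It is also invariant under $U(m)$. Averaging an interior point over $U(m)$ gives an invariant interior point $\gamma$, which necessarily has the stated form.

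Because $\gamma$ is interior, we can write
$$\gamma=\sum_i a_iT(u^i)$$
as a finite sum in which all $a_i>0$ and the vectors $T(u^i)$ span $E$. After multiplying $\gamma$ by a constant, we may assume that all $a_i\ge2$. Choose $\kappa>0$ and linear functions $b_i$ on $E$ such that
$$\sum_ib_i(p)T(u^i)=\kappa p,\qquad |b_i(p)|\le|p|.$$

Put $n_i=\lfloor a_i\rfloor$, and define $t_i(p)\in[\frac12,2]$ by $n_it_i^{2m+2}=a_i+b_i(p)$. Let $u_p$ be the sum, over all $i$, of $n_i$ translates of $t_i^2u^i(\cdot/t_i)$. The translates are placed at fixed centers so far apart that all supports are disjoint. The conclusions follow from (5). ∎

### 3.2. Moving the flag

Fix a maximal $4R\ell$-separated set $\{x_\alpha\}\subset M$. Partition $M$ into Voronoi cells $Q_\alpha$, so that
$$B(x_\alpha,2R\ell)\subset Q_\alpha\subset\overline B(x_\alpha,4R\ell).$$
On $B(x_\alpha,6R\ell)$ take holomorphic coordinates $z_\alpha$ as in §2.2. Below, $o(1)$ denotes a quantity that tends to zero uniformly as $N\to\infty$ with $\delta$ and $\ell$ fixed.

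The Lebesgue volume $|Q_\alpha|$ in these coordinates is comparable to $\ell^{2m}$. Define $\ell_\alpha$ by
$$\ell_\alpha^{2m+2}=c_0\ell^2|Q_\alpha|, \tag{6}$$
where $c_0=c_0(m,R)>0$ is chosen so that $\ell_\alpha\le\ell$. We take $\ell$ large enough that $\ell_\alpha\ge1$.

For a family $\mathbf p=(p_\alpha)$ of points in the closed unit ball of $E$, set
$$\varphi=\varphi_{\mathbf p}=\sum_\alpha\ell_\alpha^2\,u_{p_\alpha}(z_\alpha/\ell_\alpha).$$
The summands are supported in the disjoint balls $D_\alpha=\{|z_\alpha|<R\ell_\alpha\}\subset Q_\alpha$. For large $N$ we have $\|dd^c\varphi\|_{C^2}\le C_m\delta$, so $\varphi$ is admissible when $\delta$ is small.

**Lemma 5.** *There is $\delta>0$ with the following property. For every large $\ell$ and every $N\ge N_0(\ell)$, there are holomorphic systems $f^{\mathbf p}$, depending continuously on $\mathbf p$, which are $\eta/2$-flags for $h^Ne^{-\varphi_{\mathbf p}}$ and satisfy $|f^{\mathbf p}|_{\varphi_{\mathbf p}}\le2$.*

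*Proof.* In this proof the constants are independent of $\delta$, $R$ and $\ell$.

Following Moser [Mo], define vector fields $X_t$ by
$$\iota_{X_t}(\Omega+t\,dd^c\varphi)=-d^c\varphi,\qquad 0\le t\le1.$$
Let $\Phi$ be the inverse of their time-one flow. Then $\Phi^*\Omega=\Omega_\varphi$, and $\Phi$ is the identity outside a compact subset of $\bigcup D_\alpha$.

In the coordinates $z_\alpha/\ell_\alpha$, the field $X_t$ is the Moser field of $u_{p_\alpha}$ for a form that is $C^\infty$-close to $\Omega_0$. Hence $X_t$ and $\Phi-\mathrm{id}$ have $C^2$ norm at most $C\delta$ in these coordinates. Returning to the coordinates $z_\alpha$ and using $\ell_\alpha\ge1$, we get
$$|D\Phi-I|+|D^2\Phi|\le C\delta. \tag{7}$$
The displacement itself may be large.

The unitary connections on $\Phi^*(L^N,h^N)$ and on $(L^N,h^Ne^{-\varphi})$ have the same curvature. They coincide outside a compact subset of $\bigcup D_\alpha$. Each $D_\alpha$ is simply connected and has connected boundary. So the identity extends across the balls to a unique unitary isomorphism $A$ that preserves the connections.

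Put $\sigma=A(\Phi^*f^0)$, with $f^0$ as in (4). Then
$$|\sigma|_\varphi=|f^0|\circ\Phi,\qquad \nabla\sigma=A\circ\nabla f^0\circ D\Phi .$$
By (7), $\sigma$ is a $(1-C\delta)\eta$-flag. Since $\nabla f^0$ is complex linear, $\bar\partial\sigma$ is obtained by replacing $D\Phi$ with its antilinear part. Hence (4) and (7) give
$$\|\bar\partial\sigma\|_{C^1,\varphi}\le C\delta.$$

Set $f^{\mathbf p}=P_\varphi\sigma$. By Lemma 2, it differs from $\sigma$ by at most $C\delta$ in $C^1$. For small $\delta$ it therefore has the required properties. Finally, $\Phi$, $A$ and $P_\varphi$ all depend continuously on $\mathbf p$. ∎

We now fix $\delta$, and with it $R,\kappa,\gamma$ and $c_0$. Constants below may depend on these, but not on $\ell$, $\varepsilon$, $N$ or $\mathbf p$.

Let $Z_k^{\mathbf p}$ be the zero sets of $f^{\mathbf p}$, and define
$$W_k=\sum_{j=1}^k\binom kj\varphi\,(dd^c\varphi)^{j-1}\wedge\Omega^{k-j}-c_0\ell^2\gamma_k\Omega^{k-1}.$$
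The last term is closed, so $dd^cW_k=\Omega_\varphi^k-\Omega^k$. Together with Lemma 3, this gives
$$[Z^{\mathbf p}_k]-\Omega^k=dd^c(U_k+W_k). \tag{8}$$
By Lemma 4, (5) and (6), the tuple $W=(W_k)$ satisfies
$$|W|\le C\ell^2,\qquad \frac1{|Q_\alpha|}\int_{Q_\alpha}W\,dV=c_0\kappa\ell^2p_\alpha+o(1), \tag{9}$$
where the mean is taken in the coordinates $z_\alpha$.

Thus we can prescribe the local means of $W$ within a range of size $\ell^2$. The local mass of $U=(U_k)$, on the other hand, is bounded independently of $\ell$.

### 3.3. The degree argument

Let $0<\varepsilon\le1$ and $\lambda=\varepsilon\sqrt N$. The space $\Pi_\lambda$ is defined by the original metric; in the rescaled metric it consists of the forms of frequency at most $\varepsilon$.

Let $\mathcal H$ be the finite-dimensional space of tuples
$$\beta=(dd^c\psi_1,\dots,dd^c\psi_m),$$
where $\psi_k\in\Pi_\lambda$ is real of type $(m-k,m-k)$. Write $\langle U,\beta\rangle=\sum_k\int U_k\wedge\beta_k$.

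On a Kähler manifold $\Delta$ commutes with $dd^c$, so the components of $\beta$ lie in $\Pi_\lambda$. After rescaling, Lemma 1(i) and Lemma 3(ii) give
$$\|\nabla\beta\|_{L^1}\le C\varepsilon\|\beta\|_{L^1},\qquad |\langle U,\beta\rangle|\le C_1\|\beta\|_{L^1}. \tag{10}$$

Let $\beta_\alpha$ be the mean of $\beta$ over $Q_\alpha$ in the coordinates $z_\alpha$. Apply the Poincaré inequality on the balls $\{|z_\alpha|<5R\ell\}$, which have bounded overlap. Coordinate derivatives and covariant derivatives differ there by $o(1)|\beta|$. Hence
$$\sum_\alpha\int_{Q_\alpha}|\beta-\beta_\alpha|\le\big(C\ell\varepsilon+o(1)\big)\|\beta\|_{L^1}. \tag{11}$$

Use the Euclidean Hodge star to identify $\beta_\alpha$ with an element of $E$, and define
$$p_\alpha(\beta)=\frac{\beta_\alpha}{\max(1,|\beta_\alpha|)}.$$
This is continuous in $\beta$, and $p_\alpha\cdot\beta_\alpha\ge|\beta_\alpha|-1$. For $\mathbf p=\mathbf p(\beta)$, estimates (9) and (11) give
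$$
\begin{aligned}
\langle W,\beta\rangle&\ge c_0\kappa\ell^2\sum_\alpha|Q_\alpha|\big(|\beta_\alpha|-1\big)-\big(C\ell^3\varepsilon+o(1)\big)\|\beta\|_{L^1}\\
&\ge\big(c_0\kappa\ell^2-C_2\ell^3\varepsilon-o(1)\big)\|\beta\|_{L^1}-B,
\end{aligned}
$$
where $B=c_0\kappa\ell^2\sum_\alpha|Q_\alpha|$ does not depend on $\beta$.

Choose $\ell$ so that $c_0\kappa\ell^2\ge C_1+3$. Next choose $\varepsilon$ so that $C_2\ell^3\varepsilon\le1$. Finally choose $N_0$ so that all the preceding requirements hold and the $o(1)$ term is at most $1$. With (10) we obtain
$$\langle U+W,\beta\rangle\ge\|\beta\|_{L^1}-B\qquad\text{when }\mathbf p=\mathbf p(\beta). \tag{12}$$

Define $\Psi:\mathcal H\to\mathcal H^*$ by letting $\Psi(\beta)$ be the functional $\langle U+W,\cdot\rangle$ associated with $\mathbf p(\beta)$. By (8),
$$\Psi(\beta)\big((dd^c\psi_k)_k\big)=\sum_{k=1}^m\Big(\int_{Z_k^{\mathbf p(\beta)}}\psi_k-\int_M\Omega^k\wedge\psi_k\Big). \tag{13}$$
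The systems $f^{\mathbf p}$ vary continuously and remain transverse, so $\Psi$ is continuous.

By (12), $\Psi(\beta)(\beta)>0$ on a sufficiently large Euclidean sphere in $\mathcal H$. After identifying $\mathcal H^*$ with $\mathcal H$, the map $\Psi$ has degree one on the enclosed ball. It therefore vanishes at some $\beta$.

For this $\beta$, formula (13) gives (1) for every $k$ and every real $\psi\in\Pi_\lambda$ of type $(m-k,m-k)$. The Laplacian is real and preserves type, and both sides of (1) vanish on forms of the other types. Thus all the $Z_k^{\mathbf p(\beta)}$ are $\varepsilon\sqrt N$-designs.

Smoothness, separation and (2) follow from Lemma 3(i) on returning to the metric $\omega$. The number of points of $Z_m$ is given by (1) with $\psi=1$. This proves Theorems 1 and 2. ∎

## 4. Proof of Theorem 3

We now use the original metric again. For an effective cycle $Z$ of class $N^kc_1(L)^k$, the current $N^{-k}[Z]-\omega^k$ has bounded total mass, by Wirtinger's theorem. If $Z$ is a $\lambda$-design with $\lambda\ge1$, Lemma 1(ii) gives
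$$D_a(Z)\le C_a\lambda^{-a}. \tag{14}$$
Together with Theorem 2, this proves the upper bound.

For the lower bound we use the usual argument with empty balls; compare [LO] in the point case. Let $r=b/\sqrt N$, with $b>0$ small. Choose at least $cr^{-2m}$ disjoint balls $B(y_i,2r)$.

If $Z$ meets $B(y_i,r)$, Lelong's inequality shows that $Z$ has volume at least $cr^{2m-2k}$ in $B(y_i,2r)$. The total volume of $Z$ is $O(N^k)$. So the number of such indices is at most
$$CN^kr^{2k-2m}=Cb^{2k}r^{-2m}.$$
For small fixed $b$, at least half of the balls $B(y_i,r)$ therefore miss $Z$.

Let $P$ be a sum of standard nonnegative bump functions of height $r^a$, one in each of these empty balls. Then
$$\|P\|_{C^a}\le C_a,\qquad P|_Z=0,\qquad \int_MP\,\omega^m\ge cr^a .$$
Testing against $\psi=P\omega^{m-k}$ gives $D_a(Z)\ge c_aN^{-a/2}$. Comparison with (14) shows that a $\lambda$-design has $\lambda\le C\sqrt N$. ∎

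## 5. Proof of Propositions 1 and 2

Put $r_0=N^{-1/2}$, and consider the measures
$$\mu=[Z_k]\wedge\omega^{m-k},\qquad \mu_0=N^k\omega^m,\qquad \nu=\mu-\mu_0 .$$
For $k=m$, the measure $\mu$ is the counting measure of the zeros. The measures $\mu$ and $\mu_0$ have the same total mass, which is $O(N^k)$.

By (2), $\|\nu\|_{c\sqrt N}\le CN^k$. Lemma 1(ii) therefore gives
$$\Big|\int P\,d\nu\Big|\le C_jN^{k-j}\|\Delta^jP\|_{L^1}\qquad(j>m). \tag{15}$$

### 5.1. The case $s\ne0$

Using a smooth dyadic partition of unity in the variable $\rho$, write $G_s=\sum_{i\ge0}G^i$. Here $G^0$ is supported where $\rho\le r_0$. For $i\ge1$, the symmetric kernel $G^i$ is supported where $\rho\asymp2^ir_0$, and
$$|\nabla_w^{2j}G^i(z,w)|\le C_j(2^ir_0)^{-s-2j}.$$

By (15), for $i\geq1$ and every $z$,
$$\Big|\int G^i(z,w)\,d\nu(w)\Big|\le C_jN^{k-j}(2^ir_0)^{2m-s-2j}=C_jN^{k-m+s/2}\,2^{i(2m-s-2j)} .$$
Choose $j>m$ with $2j>2m-s$. By symmetry,
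$$\iint G^i\,d\mu\,d\mu-\iint G^i\,d\mu_0\,d\mu_0=\iint G^i(z,w)\,d\nu(w)\,d(\mu+\mu_0)(z).$$
The terms with $i\ge1$ therefore contribute $O(N^{2k-m+s/2})$ in total.

It remains to treat $G^0$. Since $s<2m$,
$$\iint|G^0|\,d\mu_0\,d\mu_0\le CN^{2k}r_0^{2m-s}=CN^{2k-m+s/2}.$$
The same bound holds for the integral against $\mu\otimes\mu$ off the diagonal, for the following reasons.

- If $k<m$ and $s<2(m-k)$, then (2) gives $\int|G^0(z,w)|\,d\mu(w)\le Cr_0^{2m-2k-s}$.
- If $k=m$, separation shows that each zero has a bounded number of other zeros within distance $O(r_0)$, and each of them contributes $O(r_0^{-s})$.

This proves both propositions for $s\neq0$.

### 5.2. The case $s=0$

Write
$$G_0=-\log(\rho/r_0)+\log\sqrt N .$$
The argument of §5.1 applies to the first term. The bounds for $G^i$ acquire a factor $1+i$, which does not affect the summation.

For $k<m$, the constant term contributes equally to the energies of $\mu$ and $\mu_0$. For $k=m$, it contributes $(n^2-n)\log\sqrt N$ to $\mathcal E_0(Z)$ and $n^2\log\sqrt N$ to $I_0N^{2m}$. The difference is the term $-n\log\sqrt N$ in Proposition 1. ∎
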